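\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Kbar}{\bar{K}}
\newcommand{\Kab}{K^{\mathrm{ab}}}
\newcommand{\Kbr}{\breve{K}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\sat}{\mathrm{sat}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\frg}{\mathfrak{g}}
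\newcommand{\frn}{\mathfrak{n}}
\newcommand{\fru}{\mathfrak{u}}
\newcommand{\hh}{\hat{h}}

\begin{document}

\title[Small points over $p$-adic Lie extensions]{Points of small height over $p$-adic Lie extensions of number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a number field and $L$ be the compositum of $\Kab$ with finitely many $p$-adic Lie extensions of $K$, each having its Lie algebra spanned by inertia above $p$. We prove that, on the multiplicative group or on any abelian variety, every point of bounded degree over $L$ and of sufficiently small height has a multiple defined over one fixed number field. This yields the Bogomolov property for the $p$-adic Galois representation of every newform at every prime. It also yields R\'emond's lower bound for division points at finitely many primes on a class of abelian varieties containing all elliptic curves over number fields.
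\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $K$ be a number field, $\Kbar$ be an algebraic closure of $K$ and $\Kab$ be the maximal abelian extension of $K$ in $\Kbar$. For a subextension $F$, put $G_F=\Gal(\Kbar/F)$. Let $B$ be either the multiplicative group $\Gm$ with the logarithmic Weil height $\hh$, or an abelian variety over $K$ with the N\'eron--Tate height $\hh$ of a symmetric ample line bundle. We write $B$ additively, and a multiple always means a non-zero integral multiple. Following Bombieri--Zannier (\cite{BZ}), we say that $B(F)$ has the Bogomolov property if $\hh$ has a positive lower bound on its non-torsion points. This holds for $F=\Kab$ by Amoroso--Dvornicich, Amoroso--Zannier and Baker--Silverman (\cite{AD}, \cite{AZ}, \cite{BS}). For an elliptic curve $E$ over $\bQ$, Habegger (\cite{Ha}) proved it for $F=\bQ(E_\tors)$ and $B=\Gm$ or $E$, using a supersingular prime.

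Two lines of questions extend these theorems. Amoroso--Terracini (\cite{AT}) asked which Galois representations cut out fields with the Bogomolov property, and treated certain modular forms with $a_p=0$. Conti--Terracini (\cite{CT}) treated $p$-adic representations under a largeness hypothesis on the local image and a hypothesis on the center of the global image. Both works concern $B=\Gm$.

The second line starts from a subgroup $\Gamma\subseteq B(\Kbar)$ of finite rank. Let $\Gamma_\sat$ be the group of points having a multiple in $\End(B_{\Kbar})\Gamma$. A conjecture of R\'emond (\cite{Re}) predicts that $\hh$ has a positive lower bound on $B(K(\Gamma))\setminus\Gamma_\sat$. For torsion $\Gamma$, this is a case of David's relative Lehmer conjecture. For $B=\Gm$, certain towers of $p$-power radicals were handled by Amoroso and Plessis (\cite{Am}, \cite{Pl}).

We treat both questions when the non-abelian part of the extension involves only finitely many primes. Consider the following condition on a $p$-adic Lie extension of $K$ with Lie algebra $\frg$.
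\begin{itemize}
\item[(R)] The Lie algebras of the inertia groups at all places above $p$ span $\frg$.
\end{itemize}
It means that no infinite Galois subextension has finite inertia groups at all places above $p$. A conjecture of Fontaine--Mazur (\cite[Conjecture 5a]{FM}) asserts that (R) holds whenever only finitely many places ramify. Our main result is the following.

\begin{thm}\label{main}
Let $S$ be a finite set of primes. For each $p\in S$, let $L_p/K$ be a $p$-adic Lie extension satisfying {\rm (R)}. Let $L$ be the compositum of $\Kab$ and the fields $L_p$. Then there is a finite extension $K_0/K$ with the following property. For any $D\geq 1$ there exists $\varepsilon>0$ such that every $P\in B(\Kbar)$ with
\[
[L(P):L]\leq D,\qquad \hh(P)<\varepsilon
\]
has a multiple in $B(K_0)$.
\end{thm}

The variety $B$ need not be related to $L$, and nothing is assumed about its reduction, about residue degrees in $L$ or about the centers of the Galois groups.

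\begin{cor}\label{bog}
In Theorem \ref{main}, suppose that every $\Gal(L_p/K)$ has a reductive Lie algebra. Then, for any $D$, the height $\hh$ has a positive lower bound on the non-torsion points of $B$ of degree at most $D$ over $L$.
\end{cor}

\begin{cor}\label{remond}
Suppose that $K(B[p^\infty])/K$ satisfies {\rm (R)} for every $p\in S$. Let $\Gamma_0\subseteq B(\Kbar)$ be a finitely generated group, and $\Gamma$ be the group of points $\gamma$ with $n\gamma\in\Gamma_0$ for some $n\geq1$ whose prime factors lie in $S$. Then, for any $D$, the height $\hh$ has a positive lower bound on the points of $B(\Kbar)\setminus\Gamma_\sat$ of degree at most $D$ over $\Kab(\Gamma)$.
\end{cor}

In Proposition \ref{examples} we verify (R), for every $p$, for newforms, for $\Gm$, for elliptic curves over any number field, and for abelian varieties with complex multiplication, with real multiplication or with open symplectic Galois image. The corollaries are therefore unconditional in these cases. For example, if $E$ is any elliptic curve over $K$ and $n\geq1$, then $B(\Kab(E[n^\infty]))$ has the Bogomolov property for every $B$. Corollary \ref{criterion} determines exactly which finitely ramified $p$-adic Lie extensions satisfying (R) have the Bogomolov property for $\Gm$.

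The proof has two parts. The first converts Sen's theorem on upper ramification groups into a congruence $\sigma y\equiv y$ coming from lower ramification groups. It shows that a point of the $n$-th layer of the tower has large height unless a multiple of it lies in the previous layer. This kind of argument goes back to \cite{AD}, \cite{BS} and \cite{Ha}, and Sen's theorem was used for this purpose in \cite{CT}. The difficulty is that a small point may be a division point, of huge order, of a point of a much lower layer. Earlier papers remove the resulting Kummer cocycle by explicit descent or by a central element. The second part of our proof removes it for an arbitrary Lie group. Sums of boundedly many elements of a $p$-adic matrix group fill an open subset of an affine space, and this provides annihilators of the form
\[
m(g-g')-\sum_{i=1}^k(b_i-a_i),\qquad m>k,
\]
with $m$ and $k$ fixed. The integer $m$ is $p$-adically small, which makes the relation possible. It is large as a real number, which allows us to choose the relation so that it does not annihilate the point.

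We do not prove R\'emond's conjecture in full. Our constants depend on $S$, and we do not know (R) for an arbitrary abelian variety. What the method gives for all division points, and without (R), is stated in Theorem \ref{general}.

\section{Preliminaries on heights and wild inertia}\label{prelim}

This section collects two estimates on points $p$-adically close to the origin and introduces the filtration used in the rest of the paper.

\subsection{Heights and neighborhoods of the origin}

Put $\|P\|=\hh(P)$ if $B=\Gm$ and $\|P\|=\hh(P)^{1/2}$ otherwise. This is a $G_K$-invariant norm on the $\bQ$-vector space $M=B(\Kbar)\otimes\bQ$. We denote the image of $P$ in $M$ by $\bar P$. The length of $\theta=\sum n_gg\in\bZ[G_K]$ is $\sum|n_g|$ and its degree is $\sum n_g$. Write $\deg_F(P)=[F(P):F]$. If $F$ and $F'$ are Galois over $K$ and $\theta$ has length at most $\ell$, then
\begin{equation}\label{deg}
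\begin{gathered}
\|\theta P\|\leq\ell\|P\|,\qquad \deg_F(\theta P)\leq\deg_F(P)^\ell,\\
\deg_{F\cap F'}(P)\leq\deg_F(P)\deg_{F'}(P).
\end{gathered}
\end{equation}
If a closed subgroup $\Sigma\subseteq G_K$ fixes $\bar P$, then $s\mapsto sP-P$ is a cocycle with finitely many values in $B_\tors$. Hence $\Sigma$ fixes a multiple of $P$. We call its class in $H^1(\Sigma,B_\tors)$ the Kummer class of $P$. It vanishes if and only if $P$ is the sum of a torsion point and a point fixed by $\Sigma$.

Let $w$ be a place of $\Kbar$ above a prime $p$. Let $\Kbr$ be the completed maximal unramified extension of the completion of $K$ at $w$. We embed $\Kbar$ by $w$ into an algebraic closure $\bC$ of $\Kbr$, with valuation $v$ normalized by $v(p)=1$. Put $K'=K(B[15])$ and $\Kbr'=K'\Kbr$.

An abelian variety $B$ has semi-stable reduction over $K'$ (\cite[Expos\'e IX]{SGA7}). Raynaud's uniformization (\cite{BL}) gives an extension $\cE$ of an abelian scheme by a split torus over $\cO_{\Kbr'}$ and an analytic homomorphism inducing a Galois equivariant surjection $\cE(\bC)\to B(\bC)$. Its kernel $\Lambda$ is a lattice contained in $\cE(\Kbr')$. For $B=\Gm$, put $\cE=\Gm$ and $\Lambda=0$. For $\delta>0$, let $B_w(\delta)\subseteq B(\bC)$ be the image of the group of points of $\cE(\cO_\bC)$ which reduce to the origin modulo the ideal $\{v\geq\delta\}$. The formal group law shows
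\begin{equation}\label{formal}
pB_w(\delta)\subseteq B_w(\min\{2\delta,\delta+1\}).
\end{equation}

\begin{lem}\label{close}
Let $E/\Kbr'$ be a finite extension and $\tau\in\Gal(\bC/\Kbr')$. Suppose that $v(\tau y/y-1)\geq\delta$ for all $y\in E^\times$. Then $\tau Q-Q\in B_w(\delta)$ for all $Q\in B(E)$.
\end{lem}
\begin{proof}
Since $H^1(\Gal(\bC/E),\Lambda)=0$, the point $Q$ lifts to $\cE(E)$. The abelian quotient of $\cE$ is proper and torsors under a split torus over $\cO_E$ are trivial. Hence the lift is the sum of an $E$-point $t$ of the torus and a point $z\in\cE(\cO_E)$. By assumption, both $\tau t-t$ and $\tau z-z$ are integral and reduce to the origin modulo $\{v\geq\delta\}$.
\end{proof}

We give $G_K$ its Haar probability measure. The next lemma is a form of Liouville's inequality, used in this way in \cite{BS}.

\begin{lem}\label{liouville}
For any $\delta,\eta>0$ there exists $\varepsilon>0$ with the following property. If $R\in B(\Kbar)$ is non-torsion and $gR\in B_w(\delta)$ for all $g$ in a subset of $G_K$ of measure at least $\eta$, then $\|R\|\geq\varepsilon$.
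\end{lem}
\begin{proof}
We may assume that the line bundle is very ample. Embed $B$ into a projective space over $K$ with the origin at $(1:0:\cdots:0)$, and let $x_i$ be the affine coordinates. For $\Gm$, use the coordinate $t-1$. The Weil height $h$ of this embedding satisfies $\hh\geq h-C_0$ for a constant $C_0$.

Choose $C$ with $\eta C\log p\geq(C_0+1)[K:\bQ]$. By \eqref{formal}, there is $k$ such that $v(x_i)\geq C$ on $p^kB_w(\delta)$ for all $i$. As $p^kR\neq0$, some coordinate $y=x_i(p^kR)$ is non-zero, and
\[
h(p^kR)\geq h(y^{-1})\geq\frac{\log p}{[K:\bQ]}\int_{G_K}\max\{0,v(gy)\}\,dg\geq C_0+1.
\]
Thus $\|R\|\geq p^{-k}$.
\end{proof}

\subsection{Extensions of Lie type}\label{setup}

Let $L/K$ be any Galois extension with group $G$. For a place $w$ of $\Kbar$ above $p$, let $\cP_w\subseteq G$ be the wild inertia group. We say that $L/K$ is \emph{of Lie type at $p$} if $G$ has a closed normal subgroup $N$ which is a $p$-adic Lie group and contains an open subgroup of $\cP_w$ for every $w\mid p$.

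\begin{lem}\label{lietype}
The following extensions of $K$, and their finite composita, are of Lie type at $p$: an $l$-adic Lie extension for any prime $l$, the field $\Kab$, and the field generated by all division points of a finitely generated subgroup of $B(K)$.
\end{lem}
\begin{proof}
For a compositum of two fields, take $N=G\cap(N_1\times N_2)$. For an $l$-adic Lie extension, take $N=G$ if $l=p$ and $N=1$ otherwise. For $\Kab$ there are finitely many groups $\cP_w$, each a finitely generated $\bZ_p$-module by local class field theory, and we take the group they generate. The division points of $p$-power order generate a $p$-adic Lie extension. Those of order prime to $p$ generate an extension with finite $\cP_w$, since it is tamely ramified above $p$ after base change to $K'$.
\end{proof}

For the rest of this subsection, assume that $L/K$ is of Lie type at $p$ and that $K(B_\tors)\subseteq L$. Let $T$ be the $p$-adic Tate module of $B$, and put $V=T\otimes\bQ_p$, so that $B[p^\infty]=V/T$. We refer to \cite[Chapters 4, 8 and 9]{DDMS} for uniform pro-$p$ groups and their Lie lattices.

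Let $\frn\subseteq\Lie(N)$ be the span of the Lie algebras of all $\cP_w$ with $w\mid p$. It is stable under $G$, hence an ideal. Choose a characteristic open uniform subgroup $N'$ of $N$ and put
\[
\fru=\frn\cap\log N',\qquad U_n=\exp(p^n\fru)\quad(n\geq0).
\]
Each $U_n$ is a uniform normal subgroup of $G$ and contains an open subgroup of every $\cP_w$. Choose a basis $X_1,\ldots,X_r\in\fru$ of $\frn$ and places $w_i\mid p$ with $\exp(X_i)\in\cP_{w_i}$. After scaling, the elements $\exp(X_i)$ act trivially on $K'$ and on the prime-to-$p$ torsion of $B$. They generate an open subgroup of $U_0$. Thus, multiplying $\fru$ and the $X_i$ by a power of $p$, we may and do assume the following:
\begin{equation}\label{small}
\begin{gathered}
U_0\text{ acts trivially on }K',\text{ on the prime-to-}p\text{ torsion of }B,\\
\text{on }T/p^2T\text{ and on }\fru/p^2\fru.
\end{gathered}
\end{equation}

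Fix $c\geq1$ with $p^{c-1}\fru\subseteq\sum_i\bZ_pX_i$. Let $G_K'$ be the open subgroup of $G_K$ acting trivially on $\fru/p^c\fru$. For $n\geq2c$, the logarithm induces a $G$-equivariant group isomorphism $U_{n-c}/U_n\simeq p^{n-c}\fru/p^n\fru$. Put
\[
\sigma_{i,n}=\exp(p^{n-c}X_i)\in\cP_{w_i}\cap U_{n-c}.
\]
Then, in the group $G/U_n$,
\begin{equation}\label{generate}
\begin{gathered}
\text{the }\sigma_{i,n}\text{ generate a subgroup containing }U_{n-1}/U_n,\\
\text{and they commute with the image of }G_K'.
\end{gathered}
\end{equation}

Finally, let $L^{(n)}$ be the fixed field of $U_n$, and put
\[
\Omega_n=G_{L^{(n)}},\qquad W=\Hom_{\bQ_p}(\frn,V).
\]
The groups $\Omega_n$ are normal in $G_K$ and their intersection is $G_L$. The space $W$ is a continuous representation of $G_K$.

\section{Lower bounds from ramification and Frobenius}\label{lower}

We prove two lower bounds in this section. One comes from wild inertia and applies to high layers of the tower. The other comes from a central Frobenius element and will be applied at the bottom of the tower.

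\subsection{From upper to lower ramification}

We keep the assumptions of Subsection \ref{setup}. Let us recall Sen's theorem (\cite{Sen}). Let $J$ be a $p$-adic Lie group which is the Galois group of an extension of $\Kbr$. Let $J_n$ be open normal subgroups such that, for large $n$, the group $J_n$ is uniform and $J_{n+1}=J_n^p$. Let $e$ be the absolute ramification index of $\Kbr$. Then there is a constant $a\geq0$ such that the upper ramification groups satisfy
\begin{equation}\label{sen}
J^{ne+a}\subseteq J_n\subseteq J^{ne-a}
\end{equation}
for all large $n$.

\begin{lem}\label{congruence}
There exist $\delta>0$ and $n_0\geq2c$ such that, for every $i$ and every $n>n_0$, we have at the place $w_i$
\[
v(\sigma_{i,n}y/y-1)\geq\delta\qquad\text{for all non-zero }y\in L^{(n)}\Kbr.
\]
\end{lem}
\begin{proof}
Fix $i$ and write $\cP=\cP_{w_i}$ and $\sigma=\sigma_{i,n}$. The inertia group $\Gal(L\Kbr/\Kbr)$ is $\cP\rtimes C$ with $C$ procyclic of order prime to $p$. As $\cP$ is a finitely generated pro-$p$ group, its automorphism group has an open pro-$p$ subgroup. Hence an open subgroup $C_0$ of $C$ is central, and $J=\cP\rtimes(C/C_0)$ is a $p$-adic Lie group, say of dimension $d$. Put $J_n=\cP\cap U_n$. For large $n$ we have $J_n=\exp(p^n(\fru\cap\Lie(\cP)))$, so that \eqref{sen} applies.

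Let $E_n/\Kbr$ be the extension with group $J/J_n$ and $\pi$ be a uniformizer of $E_n$. Put $u=(n-c)e-a$, so that $\sigma\in J^u$. Choose an integer $c'\geq c+(2a+1)/e$. Then $J^t\subseteq J_{n-c'}$ for $t\geq u-1$ and $n$ large. The image of $\sigma$ in $J/J_n$ lies in the lower ramification group of index
\[
\int_0^u[J:J^tJ_n]\,dt\geq[J:J_{n-c'}]=p^{-dc'}[J:J_n]
\]
(\cite[Chapter IV]{Se}). Since $v(\pi)=1/(e[J:J_n])$, we obtain $v(\sigma\pi/\pi-1)\geq p^{-dc'}/e$.

The element $y$ lies in a finite tame extension $E$ of $E_n$ which is Galois over $\Kbr$. We can write $E=E_n(\varpi)$ with $\varpi^m=\pi$ and $p\nmid m$. Then $\sigma\varpi/\varpi$ is a principal unit with $m$-th power $\sigma\pi/\pi$, so it satisfies the same inequality. As $y$ is the product of a power of $\varpi$ and a unit of $\cO_E=\cO_{\Kbr}[\varpi]$, the inequality also holds for $y$.
\end{proof}

We fix such $\delta$ and $n_0$. The congruence passes to extensions of bounded degree by perturbing an Eisenstein polynomial, as in the work of Krasner and Deligne (\cite{De}).

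\begin{lem}\label{extend}
Let $n>n_0$ and $Q\in B^j(\Kbar)$ with $\deg_{L^{(n)}}(Q)\leq D$. For each $i$, there exists $\tau\in G_K$ which agrees with $\sigma_{i,n}$ on $L^{(n)}$ and satisfies $\tau Q-Q\in B_{w_i}(\delta/D)^j$.
\end{lem}
\begin{proof}
Work at $w_i$, and put $\sigma=\sigma_{i,n}$ and $\tilde L=L^{(n)}\Kbr$. Choose a finite Galois extension $E/\Kbr$ with $\Kbr'\subseteq E\subseteq\tilde L$ such that $d=[E(Q):E]$ equals $[\tilde L(Q):\tilde L]\leq D$. Let $\varpi$ be a uniformizer of $E(Q)$ and $f$ be its minimal polynomial over $E$. This polynomial is Eisenstein and remains irreducible over $\tilde L$.

By Lemma \ref{congruence}, the element $f^\sigma(\varpi)=f^\sigma(\varpi)-f(\varpi)$ has valuation at least $dv(\varpi)+\delta$. Hence $f^\sigma$ has a root $\varpi'$ with $v(\varpi'/\varpi-1)\geq\delta/d$. Extend $\sigma|_{\tilde L}$ to an automorphism $\tau$ of $\bC$ sending $\varpi$ to $\varpi'$. An element of $E(Q)$ is a sum $\sum_{k<d}a_k\varpi^k$ with $a_k\in E$, whose non-zero terms have distinct valuations. Thus $v(\tau y/y-1)\geq\delta/D$ for all $y\in E(Q)^\times$, and Lemma \ref{close} applies.
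\end{proof}

\begin{prop}\label{high}
For any $D$ there exists $\varepsilon>0$ with the following property. Let $n>n_0$ and $Q=(Q_1,\ldots,Q_j)\in B^j(\Kbar)$. Suppose that $\deg_{L^{(n)}}(Q)\leq D$ and that the orbits $\Omega_{n-1}\bar Q$ and $\Omega_n\bar Q$ in $M^j$ are different. Then $\max_k\|Q_k\|\geq\varepsilon$.
\end{prop}
\begin{proof}
The group $G/U_n=G_K/\Omega_n$ permutes the $\Omega_n$-orbits in $M^j$, and likewise in $B^j(\Kbar)$. By \eqref{generate}, some $\sigma=\sigma_{i,n}$ moves $\Omega_n\bar Q$ to a different orbit.

Let $g\in G_K'$. Lemma \ref{extend}, applied to $gQ$, gives a lift $\tau$ of $\sigma\in G_K/\Omega_n$ with
\[
g(g^{-1}\tau gQ-Q)\in B_{w_i}(\delta/D)^j.
\]
By \eqref{generate}, the point $g^{-1}\tau gQ$ belongs to the orbit $\sigma\Omega_nQ$, which has at most $D$ elements. Therefore one element $Q'$ of this orbit satisfies $g(Q'-Q)\in B_{w_i}(\delta/D)^j$ on a set of measure at least $1/(D[G_K:G_K'])$. By the choice of $\sigma$, we have $\bar Q'\neq\bar Q$. Hence some coordinate $Q_k'-Q_k$ is non-torsion. Its norm is at most $2\|Q_k\|$, and we conclude by Lemma \ref{liouville}.
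\end{proof}

\subsection{Central Frobenius elements}

The following is a bounded degree version of an argument from \cite{AD}, \cite{BS} and \cite{ADZ}.

\begin{prop}\label{frob}
Let $F/K$ be a Galois extension whose group has open center. Suppose that its wild inertia group is finite at a place $w$ where $B$ has good reduction. Then, for any $D$, the norm $\|Q\|$ has a positive lower bound on the non-torsion points with $\deg_F(Q)\leq D$.
\end{prop}
\begin{proof}
As $F$ is abelian over a number field, its tame inertia group at $w$ is also finite. Thus $F$ has a finite absolute ramification index $e$ at $w$. Choose $\phi\in G_K$ in the decomposition group at $w$ which has central image in $\Gal(F/K)$ and acts on the residue field by $x\mapsto x^q$, with $q>1$. Let $\chi=\sum_{i=0}^bc_iX^i$ be the characteristic polynomial of the $q$-th power Frobenius of the reduction of $B$. For $\Gm$, this means $X-q$. Replacing $\phi$ by a power, we may assume $|c_0|>\sum_{i>0}|c_i|$ by Weil's bounds.

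For $g\in G_K$, put
\[
R_g=\sum_{i=0}^bc_i\,g^{-1}\phi^igQ.
\]
The triangle inequality shows $0<\|R_g\|\leq2|c_0|\|Q\|$. Since $g^{-1}\phi^ig\in\phi^iG_F$, the point $R_g$ takes at most $D^b$ values, each of degree at most $D^{b+1}$ over $F$. If $gQ$ is integral at $w$, then $gR_g=\chi(\phi)gQ$ reduces to the origin, so that it lies in $B_w(1/(eD^{b+1}))$.

For an abelian variety, $gQ$ is always integral. For $\Gm$, a conjugate which is not a unit at $w$ satisfies $|v(gQ)|\geq1/(eD)$. Hence, if $\|Q\|$ is below a positive constant, then $gQ$ is a unit on a set of measure at least $1/2$. In both cases Lemma \ref{liouville} applies to one of the points $R_g$, with $\eta=1/(2D^b)$.
\end{proof}

\section{Annihilation of Kummer cocycles}\label{kummer}

Proposition \ref{high} requires the point itself to have bounded degree over $L^{(n)}$, whereas its second hypothesis only concerns the point modulo torsion. Here we close this gap by applying elements of the group ring of bounded length, and then prove the main theorem.

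\subsection{Short relations in a group ring}

For a function $f$ on a group and $\theta=\sum n_gg$, write $f(\theta)=\sum n_gf(g)$.

\begin{lem}\label{relation}
Let $\cG$ be a profinite group and $\rho:\cG\to1+p^2\mathrm{M}_d(\bZ_p)$ be a continuous homomorphism. Then there exists $\ell$ with the following property. For any non-constant function $f$ from $\cG$ to a $\bQ$-vector space with finitely many values, there is $\theta\in\bZ[\cG]$ of degree zero and length at most $\ell$ such that
\[
\rho(\theta)=0,\qquad f(\theta)\neq0.
\]
\end{lem}
\begin{proof}
Let $I\subseteq\mathrm{M}_d(\bQ_p)$ be the $\bQ_p$-span of the differences $\rho(b)-\rho(a)$, and $I'$ be the span of the matrices $\rho(a)\log\rho(g)$. For $t\in\bZ_p$ we have $\rho(g)^t\in\rho(\cG)$, and differentiation at $t=0$ gives $I'\subseteq I$. The space $I'$ is stable under left multiplication by $\rho(\cG)$, hence by $\log\rho(g)$. So it contains $\rho(a)(\rho(g)-1)$, and $I'=I$.

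Choose a basis $\rho(a_i)\log\rho(g_i)$ $(1\leq i\leq k)$ of $I$. The analytic map
\[
\bZ_p^k\to I,\qquad(t_i)\mapsto\sum_{i=1}^k\rho(a_i)(\rho(g_i)^{t_i}-1)
\]
has invertible derivative at the origin. Thus its image contains a neighborhood of zero. Choose a power $m>k$ of $p$ such that this neighborhood contains $m(\rho(g)-\rho(g'))$ for all $g,g'\in\cG$, and put $\ell=2m+2k$.

After composing with a linear form, we may assume that $f$ has values in $\bQ$. Let it attain its maximum at $g$ and its minimum at $g'$. There are $b_i\in\cG$ such that
\[
\theta=m(g-g')-\sum_{i=1}^k(b_i-a_i)
\]
satisfies $\rho(\theta)=0$. Moreover, $f(\theta)\geq(m-k)(f(g)-f(g'))>0$.
\end{proof}

\subsection{Cocycles of uniform groups}

We return to the assumptions of Subsection \ref{setup}. The group $G_K$ acts on the group $Z^1(U_n,V/T)$ of continuous cocycles by $(g\kappa)(u)=g\kappa(g^{-1}ug)$. The point of the next lemma is that one representation controls these groups for all $n$.

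\begin{lem}\label{cocycle}
If $\theta\in\bZ[G_K]$ annihilates $W$, then $p^2\theta$ annihilates $Z^1(U_n,V/T)$ for every $n\geq0$.
\end{lem}
\begin{proof}
For a cocycle $\kappa$, consider the compact open subgroups of $V\rtimes U_n$ defined by
\begin{align*}
Y'&=\{(p^2x,u)\mid x\bmod T=\kappa(u)\},\\
Y&=TY'=\{(x,u)\mid x\bmod T=p^2\kappa(u)\}.
\end{align*}
They are extensions of $U_n$ by $p^2T$ and $T$, respectively. In particular, $Y$ is a finitely generated torsion-free pro-$p$ group.

Put $\mathbf{p}=p$ for odd $p$ and $\mathbf{p}=4$ for $p=2$. In the maximal quotient of $Y$ of exponent dividing $\mathbf{p}$, the subgroup $p^2T$ has trivial image. Hence the image of $T$ is central by \eqref{small}. The image of $Y'$ is a quotient of the uniform group $U_n$ of exponent dividing $\mathbf{p}$, so it is abelian. Thus the whole quotient is abelian. This means that $Y$ is powerful, and therefore uniform (\cite[Theorem 4.5]{DDMS}). Consequently, $\log Y$ is a $\bZ_p$-lattice in the Lie algebra $V\oplus\frn$.

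For $X\in\fru$, let $A_X\in p^2\End(T)$ be the logarithm of the action of $\exp(X)$. Then $\Phi_X=\sum_{i\geq0}A_X^i/(i+1)!$ is an automorphism of $T$, and the logarithm of the semidirect product is given by
\[
\log(x,\exp X)=(\Phi_X^{-1}x,X).
\]
Thus $(\log Y)/T$ is the graph of the map
\[
\eta_\kappa:p^n\fru\to V/T,\qquad X\mapsto\Phi_X^{-1}p^2\kappa(\exp X),
\]
which is therefore $\bZ_p$-linear. The assignment $\kappa\mapsto\eta_\kappa$ is additive and $G_K$-equivariant, and its kernel is killed by $p^2$. Its target $\Hom(p^n\fru,V/T)$ is a quotient of $W$, and the lemma follows.
\end{proof}

\begin{prop}\label{descent}
Let $P\in B(\Kbar)$ satisfy $\deg_L(P)\leq D$ and $\Omega_n\bar P=G_L\bar P$. Let $\theta\in\bZ[G_K]$ be an element of length at most $\ell$ annihilating $W$. Then the point $Q=p^2D!\,\theta P$ has degree at most $D^\ell$ over $L^{(n)}$.
\end{prop}
\begin{proof}
Let $\Sigma$ be the stabilizer of $\bar P$ in $\Omega_n$. It has index at most $D$ and surjects onto $U_n=\Omega_n/G_L$. Consider the cocycle $s\mapsto sP-P$ on $\Sigma$. Its restriction to $\Sigma\cap G_L$ is a homomorphism with at most $D$ values. By \eqref{small}, its prime-to-$p$ part is a homomorphism on all of $\Sigma$. Since $U_n$ is a pro-$p$ group, it follows that $s\mapsto D!(sP-P)$ is the inflation of a cocycle $\kappa\in Z^1(U_n,V/T)$.

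Let $\Sigma'$ be the intersection of the groups $a\Sigma a^{-1}$, where $a$ runs over the support of $\theta$. It has index at most $D^\ell$ in $\Omega_n$. For $s\in\Sigma'$, we have $sQ-Q=(p^2\theta\kappa)(s)$, which is zero by Lemma \ref{cocycle}.
\end{proof}

\begin{prop}\label{key}
For any $D$ there exists $\varepsilon>0$ such that every $P\in B(\Kbar)$ with $\deg_L(P)\leq D$ and $\|P\|<\varepsilon$ satisfies $\Omega_{n_0}\bar P=G_L\bar P$.
\end{prop}
\begin{proof}
Let $n\geq0$ be minimal with $\Omega_n\bar P=G_L\bar P$, and suppose $n>n_0$. We bound $\|P\|$ from below. Let $e_i$ denote the averaging operator over $\Omega_i$, acting diagonally on the tensor powers of $M$. Put $x=\bar P-e_0\bar P$. The orbit $\Omega_nx$ has at most $D$ elements and is strictly contained in $\Omega_{n-1}x$. A product of squares of at most $D$ affine linear forms then vanishes on $\Omega_nx$ and has positive average on $\Omega_{n-1}x$. Hence
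\[
(e_n-e_{n-1})x^{\otimes j}\neq0
\]
for some $j$ with $1\leq j\leq2D$. Consider the multilinear map
\[
\Psi(\theta_1,\ldots,\theta_j)=(e_n-e_{n-1})(\theta_1x\otimes\cdots\otimes\theta_jx)\qquad(\theta_i\in\bZ[\Omega_0]).
\]

By \eqref{small}, Lemma \ref{relation} applies to the action of $\Omega_0$ on the lattice $\Hom(\fru,T)$ of $W$. Let $\ell$ be the resulting constant. Suppose that $\theta_1,\ldots,\theta_{i-1}$ have been chosen with $\Psi(\theta_1,\ldots,\theta_{i-1},1,\ldots,1)\neq0$. The function
\[
a\mapsto\Psi(\theta_1,\ldots,\theta_{i-1},a,1,\ldots,1)
\]
on $\Omega_0$ is non-zero, and it has average zero since $e_0x=0$. Thus it is non-constant, and the lemma provides $\theta_i$. In this way we obtain $\theta_1,\ldots,\theta_j$ of degree zero and length at most $\ell$, which annihilate $W$ and satisfy $\Psi(\theta_1,\ldots,\theta_j)\neq0$.

Put $Q_i=p^2D!\,\theta_iP$ and $Q=(Q_1,\ldots,Q_j)$. By Proposition \ref{descent}, the degree of $Q$ over $L^{(n)}$ is at most $D^{2D\ell}$. As $\theta_i\bar P=\theta_ix$, the tensor $\bar Q_1\otimes\cdots\otimes\bar Q_j$ has different averages over $\Omega_n$ and $\Omega_{n-1}$. Hence $\Omega_n\bar Q\neq\Omega_{n-1}\bar Q$. Proposition \ref{high} bounds $\max_i\|Q_i\|$ from below independently of $P$, while $\|Q_i\|\leq p^2D!\,\ell\|P\|$.
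\end{proof}

This already gives a statement which needs no hypothesis like (R).

\begin{thm}\label{general}
Let $L/K$ be any Galois extension of Lie type at $p$. Then there is a Galois subextension $F/K$, with finite wild inertia groups above $p$, which has the following property. For any $D$ there exists $\varepsilon>0$ such that every $P\in B(\Kbar)$ with $\deg_L(P)\leq D$ and $\hh(P)<\varepsilon$ has a multiple of degree at most $D$ over $F$.
\end{thm}
\begin{proof}
Apply Proposition \ref{key} to $L(B_\tors)$, which is of Lie type at $p$ by the proof of Lemma \ref{lietype}. Let $F$ be the fixed field of $G_L\Omega_{n_0}$. For $P$ of small height we have $\Omega_{n_0}\bar P\subseteq G_L\bar P$. Thus $G_F\bar P=G_L\bar P$ has at most $D$ elements.
\end{proof}

\subsection{Proof of the main theorem}

Let $L$ now be the field of Theorem \ref{main}. By adding a prime $p$ with $L_p=K$, we may assume that $B$ has good reduction at a place above $S$. The field $L^+=L(B_\tors)$ is of Lie type at every prime by Lemma \ref{lietype}. For $p\in S$, let $W_p$ and $F_p$ be the representation $W$ and the field $(L^+)^{(n_0)}$ attached to $L^+$ and $p$. Choose a finite Galois extension $K_0/K$ such that, for every $p\in S$, the group $G_{K_0}$ acts trivially modulo $p^2$ on a stable lattice of $W_p$. This choice does not depend on $D$. Put
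\[
F=L\cap\bigcap_{p\in S}F_p.
\]

We first check that Proposition \ref{frob} applies to $F$. Its wild inertia groups above $S$ are finite. In a $p$-adic Lie extension, wild inertia above $p$ is open in inertia. Hence (R) shows that $\Gal(L/F)$ has open image in each $\Gal(L_p/K)$. These groups are virtually pro-$p$ for distinct primes $p$, so the image in their product is also open. The kernel of the map from $\Gal(L/K)$ to this product is central, since it is a normal subgroup which injects into $\Gal(\Kab/K)$. Its image in $\Gal(F/K)$ is therefore an open central subgroup.

Now let $P$ satisfy $\deg_L(P)\leq D$, and suppose that $\bar P$ is not fixed by $G_{K_0}$. We have to bound $\|P\|$ from below. Write $S=\{p_1,\ldots,p_t\}$. We claim that, if $\|P\|$ is sufficiently small, there are points $Q_0=P,Q_1,\ldots,Q_t$ with the following properties, where $C_i$ and $D_i$ are independent of $P$:
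\begin{enumerate}
\item $\|Q_i\|\leq C_i\|P\|$,
\item $Q_i$ has degree at most $D_i$ over each of $L,F_{p_1},\ldots,F_{p_i}$,
\item $\bar Q_i$ is not fixed by $G_{K_0}$.
\end{enumerate}

Suppose that $Q_{i-1}$ is given. Lemma \ref{relation}, applied to the function $g\mapsto g\bar Q_{i-1}$ on $G_{K_0}$, yields $\theta\in\bZ[G_{K_0}]$ of degree zero and bounded length which annihilates $W_{p_i}$ but not $\bar Q_{i-1}$. Put
\[
Q_i=p_i^2\,D_{i-1}!\,\theta Q_{i-1}.
\]
If $\|P\|$ is small, then Proposition \ref{key} for $L^+$ and $p_i$ shows that $Q_{i-1}$ satisfies the hypothesis of Proposition \ref{descent} with $n=n_0$. Thus $Q_i$ has bounded degree over $F_{p_i}$. The rest of (1) and (2) follows from \eqref{deg}. The vector $\bar Q_i$ is non-zero and has average zero over $G_{K_0}$, which gives (3).

By \eqref{deg}, the non-torsion point $Q_t$ has degree at most $D_t^{t+1}$ over $F$. Proposition \ref{frob} bounds $\|Q_t\|$, and hence $\|P\|$, from below. This proves Theorem \ref{main}.\qed

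\section{Applications}\label{appl}

It remains to verify (R) in the cases mentioned in Section \ref{intro}, and to determine which points with a multiple in $B(K_0)$ can be small.

\subsection{The condition (R)}

Note that (R) is insensitive to replacing $K$ by a finite extension. Simple Lie algebras are understood to be non-abelian.

\begin{lem}\label{simple}
Let $\frg$ be the Lie algebra of a $p$-adic Lie extension of $K$, and $\frn$ be the ideal spanned by the Lie algebras of the inertia groups above $p$. If $\frn$ has non-zero image in every simple quotient of $\frg$, then {\rm (R)} holds. In particular, {\rm (R)} is preserved by finite composita, and by passing to a larger $p$-adic Lie extension whose Lie algebra is an extension of $\frg$ by a solvable ideal.
\end{lem}
\begin{proof}
If $\frg/\frn$ is non-zero and has no simple quotient, then it has a one-dimensional quotient. This gives a $\bZ_p$-extension of a number field whose inertia groups above $p$ are finite, hence trivial. It is then unramified at all finite places, contrary to the finiteness of the class number. For the last assertion, note that a simple quotient kills every solvable ideal and at least one of any two commuting ideals.
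\end{proof}

\begin{prop}\label{examples}
For every prime $p$, the field cut out by each of the following representations satisfies {\rm (R)} and has a reductive Lie algebra:
\begin{enumerate}
\item the $p$-adic representation of a newform,
\item the $p$-adic Tate module of $\Gm$, or of a product of abelian varieties $A$ each of which has complex multiplication, or has an action of a totally real field of degree $\dim A$ up to isogeny, or has open Galois image in $\mathrm{GSp}_{2\dim A}(\bQ_p)$.
\end{enumerate}
\end{prop}
\begin{proof}
These representations are semisimple, so the Lie algebras are reductive. By Lemma \ref{simple}, we may treat the direct summands separately and discard those with virtually abelian image. Each remaining summand has the form $G_K\to\mathrm{GL}_d(E)$ with $E/\bQ_p$ finite, where either $d=2$, or $E=\bQ_p$ and $\frg=\mathfrak{gsp}_d$. In both cases every simple ideal of $\frg$ acts absolutely irreducibly on $E^d$.

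If $\frn$ does not contain such an ideal, then it commutes with it and so consists of scalars. This forces the Hodge--Tate weights at each embedding to be equal. However, they are $0$ and $1$ for these abelian varieties, and $0$ and $k-1$ for a newform of weight $k\geq2$ (\cite{Fa2}).
\end{proof}

\subsection{Proofs of the corollaries}

We use the theorem that $B(\Kab)$ has the Bogomolov property for every number field $K$ (\cite{AZ} for $\Gm$, \cite{BS} for abelian varieties). We also use two standard facts on a compact $p$-adic Lie group $\cG$ and a representation $V_0$ with stable lattice $T_0$ (\cite[Chapter V]{La}). The cokernel of $H^1(\cG,V_0)\to H^1(\cG,V_0/T_0)$ is finite, and $H^1(\cG,V_0)=0$ if $\Lie(\cG)$ is semisimple.

\begin{proof}[Proof of Corollary \ref{bog}]
By Theorem \ref{main}, it is enough to consider points $P$ of degree at most $D$ over $L$ with a multiple in $B(K_0)$. Enlarge $K$, and $L$ accordingly, so that $K=K_0$ and each $\Gal(L_p/K)$ is uniform. Then $H=\Gal(L/\Kab)$ is the product of the closed commutator subgroups of the groups $\Gal(L_p/K)$. These are pro-$p$ groups with semisimple Lie algebras. The group $B(L)[p^\infty]$ is an extension of a finite group by a group of the form $V_0/T_0$. It follows that $H^1(H,B(L)_\tors)$ is finite.

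Consider the Kummer class of $P$ over $\Kab$. Its restriction to $G_L$ is killed by $D!$, since it vanishes on a subgroup of index at most $D$. By the inflation-restriction sequence, the class itself is killed by an integer $m\geq1$ independent of $P$. Thus $mP\in B(\Kab)+B_\tors$, and the assertion follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{remond}]
We may assume that all endomorphisms of $B$ are defined over $K$ and that $\Gamma_0$ is an $\End(B)$-submodule of $B(K)$. Let $\Gamma_p$ be the group of $p$-power division points of $\Gamma_0$, and put $L_p=K(\Gamma_p)$. Then $\Gamma=\Gamma_0+\sum_{p\in S}\Gamma_p$. The extension $L_p/K$ satisfies (R) by Lemma \ref{simple}, so Theorem \ref{main} applies to $L=\Kab(\Gamma)$. After enlarging $K$ and $L$, it suffices to consider points $P$ with a multiple in $B(K)$, and we may assume that each $G_p=\Gal(L_p/K)$ is pro-$p$. Put $G=\Gal(L/K)$.

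We claim that, for $p\in S$, the quotient of $H^1(G,B[p^\infty])$ by the Kummer classes of $\Gamma_p$ has finite exponent. Put $C=\Gal(L/L_p)$. The group $[G,C]$ is contained in $\Gal(L/L_p\Kab)$, which has order prime to $p$. Hence every $G$-equivariant homomorphism $C\to B[p^\infty]$ has values in the finite group $B(K)[p^\infty]$. By inflation-restriction, we may thus replace $G$ by $G_p$. It then suffices to show that the Kummer classes of $\Gamma_0$ span $H^1(G_p,V)$, where $V$ is the rational $p$-adic Tate module of $B$.

This is the usual argument of Kummer theory. The Galois image in $\mathrm{GL}(V)$ contains a non-trivial homothety (\cite{Bo}). Hence $H^1(G_p,V)$ injects into $\Hom_{G_p}(R,V)$, where $R=\Gal(L_p/K(B[p^\infty]))$. The Kummer maps of generators $\gamma_1,\ldots,\gamma_s$ of $\Gamma_0$ embed $R$ into $V^s$. The representation $V$ is semisimple with commutant $\End(B)\otimes\bQ_p$ (\cite{Fa1}; this is clear for $\Gm$). So every equivariant map $R\to V$ is the Kummer map of an element $\sum\alpha_i\gamma_i\in\Gamma_0\otimes\bQ_p$ with $\alpha_i\in\End(B)\otimes\bQ_p$. This proves the claim.

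The Kummer class of $D!P$ over $K$ comes from $H^1(G,B(L)_\tors)$. Its prime-to-$S$ part vanishes on $\Gal(L/\Kab)$, whose order involves only primes of $S$. By the claim, there is $m\geq1$ independent of $P$ such that
\[
m\bar P=\bar Y+\bar\gamma\qquad\text{with }Y\in B(\Kab),\ \gamma\in\Gamma.
\]
Let $\varepsilon_0>0$ be a lower bound for the norm on the non-torsion points of $B(\Kab)$. By Dirichlet's approximation theorem, there is $J$ independent of $\gamma$ such that $\|j\gamma-\gamma_0\|<\varepsilon_0/2$ for some $1\leq j\leq J$ and $\gamma_0\in\Gamma_0$. If $\|P\|<\varepsilon_0/(2mJ)$, then $jY+\gamma_0\in B(\Kab)$ has norm less than $\varepsilon_0$ and is therefore torsion. This gives $P\in\Gamma_\sat$.
\end{proof}

Let us say that an extension $L/K$ \emph{contains a Kummer tower} if, for some finite subextension $K_1/K$, it contains $K_1(\mu_{p^\infty})$ together with a $\bZ_p$-extension of this field which is Galois over $K_1$ and whose group is $\bZ_p(1)$ as a Galois module.

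\begin{cor}\label{criterion}
Let $L/K$ be a $p$-adic Lie extension which is ramified at only finitely many places and satisfies {\rm (R)}. Then $L^\times$ has the Bogomolov property if and only if $L$ contains no Kummer tower.
\end{cor}
\begin{proof}
By inflation-restriction, $L$ contains a Kummer tower over $K_1$ if and only if $\mu_{p^\infty}\subseteq L$ and $H^1(\Gal(L/K_1),\bQ_p(1))\neq0$.

Suppose that there is none. Then $H^1(\Gal(L/K_1),L^\times_\tors)$ has finite exponent $m$ for $K_1=K_0\cap L$, where $K_0$ is as in Theorem \ref{main}. An element $\alpha\in L^\times$ of small height has a power in $K_1$. Hence $\alpha^m$ lies in $K_1$ up to a root of unity, and Northcott's theorem gives the Bogomolov property.

Conversely, suppose that $H^1(\Gal(L/K_1),\bZ_p(1))$ has an element of infinite order, with $\mu_{p^\infty}\subseteq L$. Its reductions give elements $a_n\in K_1^\times\cap(L^\times)^{p^n}$ whose orders in $K_1^\times/(K_1^\times)^{p^n}$ are unbounded. Let $\cO\subseteq K_1$ be a principal ideal domain obtained from the ring of integers by inverting finitely many primes, including those ramified in $L$. We can take $a_n\in\cO^\times$. The roots $a_n^{1/p^n}\in L$ then have unbounded order in $\cO^\times\otimes\bQ/\bZ$. Together with $\cO^\times$, they generate a non-discrete subgroup of the finite-dimensional space $\cO^\times\otimes\bR$. Thus $L^\times$ has non-torsion elements of arbitrarily small height.
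\end{proof}

\begin{rmk}
By Lemma \ref{lietype}, Theorem \ref{general} applies at every prime to the field generated by all division points of a finitely generated subgroup of $B(K)$, for any $B$. Hence, for each finite set $S$, the points of sufficiently small height over this field have multiples in a fixed subfield with finite wild inertia above $S$. This subfield is in general infinite and its Frobenius elements need not have central powers, so Proposition \ref{frob} does not apply to it.
\end{rmk}

\begin{rmk}
R\'emond's conjecture also predicts a lower bound which is polynomial in $1/D$. The passage to tensor powers in Proposition \ref{key}, followed by Lemma \ref{liouville}, makes our $\varepsilon$ decrease much faster than that. We do not know whether a polynomial bound can be reached by this method.
\end{rmk}

\end{document}
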